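\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{nb}[thm]{Remark}

\title[The mKdV flow as a limit of vortex patches]{The modified Korteweg-de Vries flow and its self-similar solutions as limits of vortex patches}
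\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53 (primary), 76B47, 35C06, 35B25}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We prove that the boundary of a vortex patch with a screened interaction follows, as the screening length tends to zero, the Goldstein-Petrich flow, whose curvature solves the modified Korteweg-de Vries equation. This covers the quasi-geostrophic shallow-water equation and the truncated Euler kernel. Convergence holds for every weak solution issued from a smooth patch, with a rate, as long as the limit curves remain embedded. The proof is a modulated energy estimate built on a nonlocal calibration.

We deduce that the small self-similar corners and logarithmic spirals of this flow are limits of vortex patches. We also show that a sharp, nearly flat corner spreads at scale $t^{1/3}$ for all large times, with the self-similar profile to first order in the slope.
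\end{abstract}

\maketitle

\section{Introduction}

We study the flow of plane curves
\begin{equation}\label{GP}\tag{GP}
\partial_t z=-\partial_s^3 z+\tfrac32\,\partial_s\bar z\,(\partial_s^2 z)^2,\qquad |\partial_s z|=1 .
\end{equation}
Let $\tau=\partial_s z$, $\nu=i\tau$, and define the curvature by $\partial_s\tau=\kappa\nu$. Then \eqref{GP} reads $\partial_t z=-\partial_s\kappa\,\nu-\frac12\kappa^2\tau$, and $u=\kappa/\sqrt2$ solves the focusing modified Korteweg-de Vries equation
\begin{equation}\label{mkdv}\tag{mKdV}
\partial_t u+\partial_s^3u+\partial_s(u^3)=0 .
\end{equation}
The self-similar solutions of \eqref{GP} are issued from the curves
\begin{equation}\label{Z0}
Z_0(s)=\frac{s}{1+i\alpha}\exp\Big(i\alpha\ln|s|+\frac{ic}2\sgn s\Big),\qquad\text{of curvature}\quad c\,\delta_0+\alpha\,\mathrm{v.p.}\frac1s .
\end{equation}
These are corners if $\alpha=0$ and double logarithmic spirals otherwise; see Perelman and Vega \cite{PV07} and Dunst and Kokocki \cite{DK21}. Correia, C\^ote and Vega \cite{CCV20} described the small self-similar solutions in Fourier space, which led to the stability results of \cite{CCV21,CC22,CC24}.

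\bigskip

A main motivation of these works is that \eqref{GP} should describe the boundary of a vortex patch. Goldstein and Petrich \cite{GP92} obtained it from the Euler equations, by discarding the interaction between distant points of the boundary and expanding what is left. To our knowledge this connection has remained formal, even for smooth curves and short times. Our purpose is to prove it.

The Euler equations have no length scale, so the cut-off has to be part of the model. We consider the transport equation in $\R^2$
\begin{equation}\label{V}\tag{V$_\e$}
\partial_tq+\dv(qv)=0,\qquad v=\nabla^\perp G_\e*q,\qquad G_\e(x)=\e^{-3}g(|x|/\e).
\end{equation}
Throughout, $g:(0,\infty)\to[0,\infty)$ is nonincreasing, locally Lipschitz, and satisfies
\begin{equation}\label{hyp}
|g'(\rho)|\le \frac{C}{\rho(1+\rho)^{8}},\qquad \int_0^\infty\rho^2g(\rho)\,d\rho=1 .
\end{equation}
The normalisation of $G_\e$ and the sign of $v$ only fix the unit and the direction of time. The two main examples are
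\begin{equation}\label{ex}
g(\rho)=9\ln_+(1/\rho)\qquad\text{and}\qquad g(\rho)=\frac2\pi K_0(\rho).
\end{equation}
The first is the Euler kernel truncated at distance $\e$, an Eulerian form of the cut-off of Goldstein and Petrich. For the second, where $K_0$ is the modified Bessel function, $G_\e*q=4\e^{-3}(\e^{-2}-\Delta)^{-1}q$. Then \eqref{V} is the quasi-geostrophic shallow-water (or Charney-Hasegawa-Mima) equation with deformation radius $\e$. For shallow-water fronts, \eqref{mkdv} was derived formally by Nycander, Dritschel and Sutyrin \cite{NDS93}, and its scaling $t^{1/3}$ is observed in simulations \cite{Bu20}.

The rigorous results on quasi-geostrophic shallow-water patches concern a fixed deformation radius, or the opposite limit towards the Euler equations. They include rotating and quasi-periodic patches \cite{DHR19,HR21}, boundary regularity \cite{MMO26}, and small decaying perturbations of a straight front \cite{YZ24}. The three-dimensional analogue of our problem is the vortex filament conjecture. There, Jerrard and Seis \cite{JSe17} derive the binormal flow from the Euler equations, assuming that the vorticity stays concentrated near a curve. For the Gross-Pitaevskii equation, del Pino, Juneman, Musso and Wei \cite{dPJMW26} construct particular solutions which follow a given binormal flow.

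\bigskip

We obtain a statement on all solutions, under an assumption at the initial time only. By a \emph{solution} of \eqref{V} we mean a distributional solution with $0\le q\le1$, weak-$*$ continuous in time and locally bounded in time in $L^1(\R^2)$. As $G_\e\in W^{1,1}$, the velocity is bounded, and global solutions are obtained for all such data by mollifying the kernel. Every solution conserves the energy
\[
P_\e(q)=\frac12\iint G_\e(x-y)\,q(x)\,(1-q(y))\,dx\,dy .
\]

\begin{thm}\label{th1}
Let $(\Omega_t)_{0\le t\le T}$ be bounded open sets whose boundary consists of finitely many disjoint embedded closed curves. Assume that these curves, oriented with $\Omega_t$ on their left, are smooth solutions of \eqref{GP}, and let $L$ be their total length.

There exists $C$, depending only on $g$ and $(\Omega_t)$, such that for all $\e\in(0,1]$ and every solution $q$ of \eqref{V},
\begin{equation}\label{main}
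\sup_{0\le t\le T}\|q(t)-\one_{\Omega_t}\|_{L^1}\le C(\sqrt\delta+\delta),
\end{equation}
where $\delta=\e^2+\|q(0)-\one_{\Omega_0}\|_{L^1}+\big(P_\e(q(0))-L\big)_+$. In particular, if $q(0)=\one_{\Omega_0}$,
\[
\sup_{0\le t\le T}\|q(t)-\one_{\Omega_t}\|_{L^1}\le C\e .
\]
\end{thm}

\begin{nb}
If $q$ solves (V$_1$), then $q(t/\e^3,x/\e)$ solves \eqref{V}. So Theorem \ref{th1} is also a long time result for a fixed equation. For $R\gg1$, the patch $R\Omega_0$ becomes $R\Omega_t$ at time $R^3t$, up to an area $O(R)$. In that time the fluid goes around the boundary of the order of $R^2$ times.
\end{nb}

\begin{nb}
There is no smallness or symmetry assumption, and $\Omega_t$ may have several components and holes. The solution $q$ need not be a patch, and we use no regularity of its level sets.
\end{nb}

\begin{nb}
Smooth closed solutions of \eqref{GP} are global, so the only restriction on $T$ is that the curves do not touch. A closed plane curve with $L\int\kappa^2ds<112$ is embedded \cite{MR23} (a circle gives $4\pi^2$), and both factors are conserved. If $\partial\Omega_0$ is such a curve, Theorem \ref{th1} therefore applies for every $T$.
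\end{nb}

We now come to self-similar solutions. They are not covered by Theorem \ref{th1}: they are unbounded curves, singular at $t=0$, and the derivatives of their curvature grow at infinity. They are nevertheless limits of vortex patches.

\begin{thm}\label{th2}
Let $c,\alpha\in\R$ be small enough, and let $S$ be the self-similar solution of \eqref{mkdv} constructed in \cite{CCV20} with $\sqrt2\,\hat S(1,0^+)=c-i\pi\alpha$. There is a unique solution $Z$ of \eqref{GP} for $t>0$ with curvature $\sqrt2S$ and such that $Z(t)\to Z(0):=Z_0$ as $t\to0^+$. Each $Z(t)$ is a properly embedded curve; let $\Omega^*_t$ be the domain on its left.

There exist $\e_j\to0$ and smooth, bounded, simply connected domains $D_j$ such that any solutions $q_j$ of \emph{(V$_{\e_j}$)} with $q_j(0)=\one_{D_j}$ satisfy
\[
q_j(t)\to\one_{\Omega_t^*}\quad\text{in }L^1_{\rm loc}(\R^2),\quad\text{locally uniformly in }t\in[0,\infty).
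\]
\end{thm}

In Theorem \ref{th2} the singularity is rounded at a scale which tends to $0$, but is much larger than $\e_j$. Our last result deals with a sharp corner and a fixed equation. Let $W_p=\{x_2>p|x_1|\}$. A \emph{front} is a solution in the sense above, except that the $L^1$ bound is required of $q-\one_{W_p}$ instead of $q$. For the kernels \eqref{ex}, every compactly supported perturbation of $\one_{W_p}$ with values in $[0,1]$ generates a global front (Remark \ref{nb:exist}). The height of a front is
\[
h(t,x_1)=p|x_1|+\int_\R\big(\one_{W_p}(x)-q(t,x)\big)\,dx_2 .
\]
If $q(t)$ is the indicator of the region above a graph, this is the graph of $h(t)$. We set
\[
\mathcal A(y)=y+2\int_y^\infty(s-y)\Ai(s)\,ds,\qquad \Ai(y)=\frac1\pi\int_0^\infty\cos(\xi^3+y\xi)\,d\xi .
\]
Thus $t^{1/3}\mathcal A(t^{-1/3}x_1)$ is the self-similar solution, with data $|x_1|$, of the linearised flow $\partial_th+\partial_{x_1}^3h=0$.

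\begin{thm}\label{th3}
There exists $p_0>0$ with the following property. For every $\varphi\in\mathcal S(\R)$ there is $C=C(g,\varphi)$ such that, for $|p|\le p_0$, every global front of \emph{(V$_1$)} and every $t\ge1$,
\[
\left|\int\Big(t^{-1/3}h(t,t^{1/3}y)-p\,\mathcal A(y)\Big)\varphi(y)\,dy\right|\le C\left(p^2+\frac{1+\|q(0)-\one_{W_p}\|_{L^1}}{t^{1/3}}\right).
\]
\end{thm}

\begin{nb}
The perturbation may be arbitrarily large. As $\mathcal A(y)\not\equiv|y|$, we get in particular $\|q(t)-\one_{W_p}\|_{L^1}\gtrsim|p|\,t^{2/3}$ for small $p$ and all large $t$.

The error $p^2$ is too large to detect the cubic term of \eqref{mkdv}. We do not prove that a sharp corner converges, as $t\to\infty$, to the exact nonlinear profile of Theorem \ref{th2}. Nor do our results apply to the Euler kernel without screening.
\end{nb}

\section{Outlook of the proof}

\subsection{Energy and calibration}

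For a patch, $v=-\oint G_\e(x-z(s))\tau(s)\,ds$. A Taylor expansion on the boundary gives a tangential velocity of order $\e^{-2}$, and the normal velocity $-\partial_s\kappa$ at leading order. To justify it directly, one would need bounds on the derivatives of the boundary, uniformly in $\e$. We avoid them by using only the energy and the weak form of the equation.

Let
\[
m(x,y)=q(x)(1-q(y))+q(y)(1-q(x)),
\]
and for $r>0$ define two measures on $\R^2\times\Sp$:
\begin{align*}
\mu_r&=\frac1{4r}\,m\Big(x+\frac r2\omega,\,x-\frac r2\omega\Big)\,dx\,d\omega,\\
\lambda_r&=\frac1{4r}\Big(q\Big(x+\frac r2\omega\Big)-q\Big(x-\frac r2\omega\Big)\Big)\,dx\,d\omega .
\end{align*}
The functions $a(\rho)=\rho^2g(\rho)$ and $b(\rho)=-\frac13\rho^3g'(\rho)$ are probability densities on $(0,\infty)$, and they are $O(\rho^{-6})$ at infinity. In polar coordinates,
\begin{equation}\label{Ppolar}
P_\e(q)=\frac14\iint G_\e(x-y)\,m(x,y)\,dx\,dy=\int_0^\infty a(\rho)\,\|\mu_{\e\rho}\|\,d\rho ,
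\end{equation}
where $\|\cdot\|$ is the total mass. So $P_\e$ is a nonlocal perimeter. We will see that the transport term $\int qv\cdot\nabla\phi$ is also linear in the measures $\mu_r$.

Extend the normal $\nu$ to a neighbourhood of $\partial\Omega_t$, and let $f$ be a cut-off function equal to $1$ on $\partial\Omega_t$. We decompose
\begin{equation}\label{decomp}
\mu_r=f\sigma\lambda_r+e_r,\qquad \sigma(x,\omega)=\sgn(\omega\cdot\nu(x)).
\end{equation}
The first term is linear in $q$. The second is a nonnegative measure, and the average of its mass is essentially the modulated energy $P_\e(q)-\int q\curl(f\tau)$. Hence the transport term is a linear functional of $q$, up to an error bounded by the modulated energy itself, and not by its square root. When $\partial\Omega_t$ solves \eqref{GP}, the linear terms cancel to second order on the curve, and Gronwall's lemma applies.

Several ingredients come from elsewhere. The comparison of a length with the circulation of an extended tangent field is due to Jerrard and Smets \cite{JSm15}, for the binormal flow. Sign functions calibrate nonlocal perimeters in the works of Cabr\'e \cite{Ca20} and Pagliari \cite{Pa20}. Subadditivity in $r$ is used by Esedo\=glu and Otto \cite{EO15} for threshold dynamics. The weighted volume error of Lemma \ref{lem:vol} follows Fischer and Hensel \cite{FH20}.

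\subsection{Organisation of the proofs and notations}

Section \ref{sec3} contains three estimates which do not involve \eqref{GP}. In Section \ref{sec4} we expand the transport term and prove Theorem \ref{th1}. Theorems \ref{th2} and \ref{th3} are proved in Section \ref{sec5}.

We write $(x_1,x_2)^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, $\curl X=\partial_1X_2-\partial_2X_1$ and $(DU)_{ij}=\partial_jU_i$. For unit vectors $\tau,\nu$ and a matrix $N$, we write $\partial_\tau=\tau\cdot\nabla$ and $N_{\tau\nu}=\tau\cdot N\nu$. The circle $\Sp$ has measure $2\pi$, and $\hat u(\xi)=\int e^{-is\xi}u(s)\,ds$. We abbreviate $G=G_\e$ and $\psi=G*q$. The constants in $O$ and $\lesssim$ may depend on $g$, on the reference curves and on the test functions, but never on $\e$, $r$ or $q$.

\section{Preliminary estimates}\label{sec3}

\begin{lem}\label{lem:cons}
Every solution conserves $\int q$ and $P_\e(q)$. If $\phi$ is smooth and constant outside a compact set, and $U=-\nabla^\perp\phi$, then
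\begin{equation}\label{transport}
\int qv\cdot\nabla\phi=-\frac14\iint\nabla G(x-y)\cdot(U(x)-U(y))\,m(x,y)\,dx\,dy .
\end{equation}
\end{lem}

\begin{proof}
The mass is conserved because $qv\in L^1$. Next, $2P_\e(q)=\|G\|_{L^1}\int q-\int q\psi$. Denote by a superscript $k$ the convolution in space with a radial approximation of the identity. Then $q^k$ is Lipschitz in time with values in $L^2$, and
\[
\frac d{dt}\int q^k\psi^k=2\int(qv)^k\cdot\nabla\psi^k .
\]
The right-hand side is bounded, and tends to $2\int qv\cdot\nabla\psi=0$ as $k\to\infty$. So $P_\e(q)$ is constant.

Since $\int\nabla G=0$, we have $\int\nabla G(x-y)\,m(x,y)\,dy=(1-2q(x))\nabla\psi(x)$. We multiply by $U(x)$ and integrate. As $\int U\cdot\nabla\psi=0$ and $U\cdot\nabla\psi=v\cdot\nabla\phi$,
\[
\iint\nabla G(x-y)\cdot U(x)\,m(x,y)\,dx\,dy=-2\int qv\cdot\nabla\phi .
\]
Symmetrising in $(x,y)$ gives \eqref{transport}.
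\end{proof}

The energy involves the weight $a$, whereas \eqref{transport} involves $b$, which is in general not bounded by a multiple of $a$. We therefore need to compare different scales. Fix $\rho_0$ with $g(\rho_0)>0$. We call a weight $k\ge0$ \emph{admissible} if $k\lesssim a$ on $(0,\rho_0]$ and $k\lesssim\rho^{-4}$ on $[\rho_0,\infty)$. By \eqref{hyp}, the weights
\begin{equation}\label{weights}
(1+\rho^2)\,b(\rho)\qquad\text{and}\qquad\rho^2\big(g(\rho/4)+(1+\rho/4)^{-8}\big)
\end{equation}
are admissible. For the second one, note that $g(\rho/4)\le g(\rho)+C\ln4$.

\begin{lem}[Comparison of scales]\label{lem:scales}
For all $x,x',y$,
\begin{equation}\label{triangle}
|q(x)-q(y)|\le m(x,y)\le m(x,x')+m(x',y).
\end{equation}
Hence $|\lambda_r|\le\mu_r$, and $\|\mu_r\|\le\|\mu_{r/j}\|$ for every integer $j\ge1$.

Moreover, let $F\ge0$ be measurable and $A\ge0$, with $F(\rho)\le F(\rho/j)+A\rho^2$ for all $\rho>0$ and all integers $j\ge1$. Then for every admissible weight $k$,
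\begin{equation}\label{scales}
\int_0^\infty kF\,d\rho\lesssim\int_0^\infty aF\,d\rho+A .
\end{equation}
\end{lem}

\begin{proof}
Let $q_1,q_2,q_3$ be the values of $q$ at $x,y,x'$. Then $m(x,y)-(q_1-q_2)=2q_2(1-q_1)\ge0$, and
\[
m(x,x')+m(x',y)-m(x,y)=2q_3(1-q_1)(1-q_2)+2(1-q_3)q_1q_2\ge0 .
\]
This proves \eqref{triangle}. Cutting a segment of length $r$ into $j$ equal parts gives $\|\mu_r\|\le\|\mu_{r/j}\|$.

In \eqref{scales}, only $\rho\ge\rho_0$ needs an argument. For $j\ge2$, on $I_j=[(j-1)\rho_0,j\rho_0]$ we have $k\lesssim j^{-4}$, and
\[
\int_{I_j}F\le j\int_{\rho_0/2}^{\rho_0}F+CAj^2\lesssim j\int_0^\infty aF+Aj^2 .
\]
It remains to sum over $j$.
\end{proof}

The last lemma of this section computes the linear term in \eqref{decomp}. Although $\sigma$ is discontinuous, the error is of second order and requires no regularity of $q$.

\begin{lem}[Consistency]\label{lem:consist}
Let $\nu=\tau^\perp$ be a smooth unit vector field on an open set $\mathcal U$, and $\sigma=\sgn(\omega\cdot\nu)$. Let $N$ be a smooth field of symmetric matrices with compact support in $\mathcal U$, and
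\[
Y[N]=\tfrac13(2N_{\nu\nu}+N_{\tau\tau})\,\tau-\tfrac23N_{\tau\nu}\,\nu .
\]
Then for all $r>0$ and all $0\le q\le1$,
\begin{equation}\label{consist}
\int(\omega\cdot N\omega)\,\sigma\,d\lambda_r=\int q\curl Y[N]+O(r^2).
\end{equation}
The estimate is uniform when $\nu$ and $N$ depend smoothly on $t\in[0,T]$.
\end{lem}

\begin{proof}
Both integrals are bounded when $r$ stays away from $0$, so we may assume that $r$ is small. Let $w(x,\omega)=(\omega\cdot N(x)\omega)\,\sigma(x,\omega)$ and
\[
\Phi(y,\ell)=\int_{\Sp}w(y+\ell\omega,\omega)\,d\omega .
\]
After a translation in $x$, the left-hand side of \eqref{consist} is
\begin{equation}\label{PhiDiff}
\frac1{4r}\int q(y)\big(\Phi(y,-r/2)-\Phi(y,r/2)\big)\,dy .
\end{equation}
For small $|\ell|$, $\Phi(\cdot,\ell)$ is supported in a fixed compact subset of $\mathcal U$. For $y$ near this set, the function $\omega\mapsto\omega\cdot\nu(y+\ell\omega)$ is $O(\ell)$-close in $C^1(\Sp)$ to $\omega\mapsto\omega\cdot\nu(y)$. So it has exactly two zeros, which are simple and depend smoothly on $(y,\ell)$. Thus $\Phi$ is the difference of the integrals of a smooth function over two arcs with smooth endpoints, and is smooth. By Taylor's formula, \eqref{PhiDiff} equals $-\frac14\int q\,\partial_\ell\Phi(\cdot,0)+O(r^2)$.

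For a test function $\chi$, we have $\int\Phi(y,\ell)\chi(y)\,dy=\iint w(x,\omega)\chi(x-\ell\omega)\,dx\,d\omega$. Differentiating at $\ell=0$ shows that $\partial_\ell\Phi(\cdot,0)=\dv\int_{\Sp}w\,\omega\,d\omega$. Write $\omega=\cos\theta\,\nu+\sin\theta\,\tau$. Since $\int_0^{2\pi}|\cos\theta|^3d\theta=\frac83$ and $\int_0^{2\pi}|\cos\theta|\sin^2\theta\,d\theta=\frac43$,
\[
\frac14\int_{\Sp}w\,\omega\,d\omega=\tfrac13(2N_{\nu\nu}+N_{\tau\tau})\,\nu+\tfrac23N_{\tau\nu}\,\tau=Y[N]^\perp .
\]
We conclude with the identity $-\dv Y^\perp=\curl Y$.
\end{proof}

\section{Asymptotics for the transport term}\label{sec4}

\subsection{The modulated energy}

Let $(\Omega_t)$ be as in Theorem \ref{th1}, $\Gamma_t=\partial\Omega_t$, and let $d(t,x)$ be the signed distance to $\Gamma_t$, positive in $\Omega_t$. Fix $d_0>0$ such that $d$ is smooth in the tube $\{|d|<3d_0\}$. There we extend the frame and the curvature by
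\[
\nu=\nabla d,\qquad\tau=-\nu^\perp,\qquad\kappa=\curl\tau=-\Delta d,
\]
so that $\partial_\tau\tau=\kappa\nu$ and $\partial_\nu\tau=0$. The normal velocity in \eqref{GP} is $-\partial_s\kappa$, that is,
\begin{equation}\label{law}
\partial_td=\partial_\tau\kappa\quad\text{on }\Gamma_t .
\end{equation}
Choose an even function $f_0\in C_c^\infty((-2d_0,2d_0))$ with $f_0\ge0$, $f_0(0)=1$ and $1-f_0(\ell)\gtrsim\min(\ell^2,1)$. Set
\[
f=f_0(d),\qquad X=f\tau,\qquad\text{so that}\quad\curl X=f\kappa-f_0'(d).
\]
Define $e_r$ by \eqref{decomp}. Lemma \ref{lem:scales}, and Lemma \ref{lem:consist} with $N=fI$, give
\begin{equation}\label{er}
e_r\ge(1-f)\mu_r\ge0,\qquad\|e_r\|=\|\mu_r\|-\int q\curl X+O(r^2).
\end{equation}
By \eqref{Ppolar}, we can fix $C_0$ such that the \emph{modulated energy}
\[
\E(t)=P_\e(q)-\int q\curl X+C_0\e^2
\]
satisfies
\begin{equation}\label{Elow}
\E\ge\e^2+\int_0^\infty a(\rho)\,\|e_{\e\rho}\|\,d\rho .
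\end{equation}
Also, by \eqref{er} and the inequality $\|\mu_r\|\le\|\mu_{r/j}\|$, the function $F(\rho)=\|e_{\e\rho}\|$ satisfies the assumption of Lemma \ref{lem:scales} with $A=O(\e^2)$. Hence
\begin{equation}\label{Eb}
\int_0^\infty(1+\rho^2)\,b(\rho)\,\|e_{\e\rho}\|\,d\rho\lesssim\E .
\end{equation}

\begin{prop}\label{prop:closure}
(1) Let $\phi$ be smooth on $[0,T]\times\R^2$ and constant outside a compact set. Let $U=-\nabla^\perp\phi$ and
\[
\Sigma[U]=-f\,(\tau\cdot\partial_\tau U)\,\tau-f\,(\nu\cdot\partial_\tau U+\tau\cdot\partial_\nu U)\,\nu .
\]
Then $t\mapsto\int q\phi$ is Lipschitz, and for almost every $t$,
\begin{equation}\label{closure}
\frac d{dt}\int q\phi=\int q\,\big(\partial_t\phi+\curl\Sigma[U]\big)+O(\E).
\end{equation}
(2) Let $R$ be a smooth vector field supported in $\{|d|\le2d_0\}$, with $|R|\lesssim d^2$. Then $\int q\curl R=O(\E)$.
\end{prop}

\begin{proof}
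\emph{Proof of (1).} The equation gives $\frac d{dt}\int q\phi=\int q\,\partial_t\phi+\int qv\cdot\nabla\phi$. In polar coordinates, with $r=\e\rho$, \eqref{transport} reads
\[
\int qv\cdot\nabla\phi=3\int_0^\infty b(\rho)\int\omega\cdot\frac{U(x+\frac r2\omega)-U(x-\frac r2\omega)}r\,d\mu_r\,d\rho .
\]
The inner integrand is $\omega\cdot M\omega+O(r^2)$, where $M$ is the symmetric part of $DU$. By \eqref{er}, $\|\mu_r\|\lesssim\|e_r\|+1+r^2$. So \eqref{Elow} and \eqref{Eb} show that the term $O(r^2)$ contributes $O(\E)$. By \eqref{decomp} and Lemma \ref{lem:consist},
\[
3\int\omega\cdot M\omega\,d\mu_r=\int q\curl Y[3fM]+O(r^2+\|e_r\|).
\]
As $M$ is trace free, $Y[3fM]=-fM_{\tau\tau}\tau-2fM_{\tau\nu}\nu=\Sigma[U]$. We integrate against $b$ and use \eqref{Eb} again.

\emph{Proof of (2).} We have $R=Y[N]$ with
\[
N=(R\cdot\tau)\,I-\tfrac32(R\cdot\nu)(\tau\otimes\nu+\nu\otimes\tau),\qquad|N|\lesssim1-f .
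\]
By Lemma \ref{lem:consist} and \eqref{er}, $|\int q\curl R|\lesssim\int(1-f)\,d\mu_r+r^2\le\|e_r\|+r^2$. We take $r=\e\rho$, integrate against $a$, and use \eqref{Elow}.
\end{proof}

\subsection{Stability and proof of Theorem \ref{th1}}

We apply Proposition \ref{prop:closure} to two test functions.

\begin{lem}\label{lem:energy}
For almost every $t\in[0,T]$, $|\E'(t)|\lesssim\E(t)$.
\end{lem}

\begin{proof}
Take $\phi=\curl X$ and $U=-\nabla^\perp\phi$. As $P_\e(q)$ is constant, \eqref{closure} gives
\[
-\E'=\int q\curl\big(\partial_tX+\Sigma[U]\big)+O(\E).
\]
We may add any gradient to the vector field on the right. Since $U^\perp=\nabla\phi$,
\[
(U\cdot\nabla)X+(DU)^TX=\nabla(U\cdot X)+(\curl X)\,U^\perp=\nabla\big(U\cdot X+\tfrac12\phi^2\big).
\]
So, with $D_t=\partial_t+U\cdot\nabla$,
\[
-\E'=\int q\curl R+O(\E),\qquad R=D_tX+(DU)^TX+\Sigma[U].
\]
Let $\beta=D_td=\partial_td-\partial_\tau\phi$. On $\Gamma_t$ we have $\phi=\kappa$, so that $\beta=0$ there by \eqref{law}. We compute the two components of $R$. First,
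\[
R\cdot\tau=D_tf+f\,\tau\cdot\partial_\tau U-f\,\tau\cdot\partial_\tau U=f_0'(d)\,\beta=O(d^2).
\]
Next, $D_t\nu=\nabla\beta-(DU)^T\nu$, and therefore $\nu\cdot D_t\tau=-\tau\cdot D_t\nu=-\partial_\tau\beta+\nu\cdot\partial_\tau U$. Hence
\[
R\cdot\nu=f\big(\nu\cdot D_t\tau+\tau\cdot\partial_\nu U-\nu\cdot\partial_\tau U-\tau\cdot\partial_\nu U\big)=-f\,\partial_\tau\beta .
\]
This vanishes on $\Gamma_t$, so it equals $d\,\tilde\beta$ for a smooth function $\tilde\beta$ supported in $\{|d|\le2d_0\}$. Then $R-\nabla(\frac12d^2\tilde\beta)=O(d^2)$, and Proposition \ref{prop:closure} (2) gives $\int q\curl R=O(\E)$.
\end{proof}

The modulated energy alone does not locate $q$: it is small for $q=0$. Let $\vartheta$ be smooth, odd and nondecreasing, with $\vartheta(\ell)=\ell$ for $|\ell|\le d_0/2$ and $\vartheta'(\ell)=0$ for $|\ell|\ge d_0$. Define
\[
\F(t)=\int(\one_{\Omega_t}-q)\,\vartheta(d)=\int|\one_{\Omega_t}-q|\,|\vartheta(d)| .
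\]

\begin{lem}\label{lem:vol}
For almost every $t\in[0,T]$, $|\F'(t)|\lesssim\F(t)+\E(t)$.
\end{lem}

\begin{proof}
Take $\phi=\vartheta(d)$. Then $U=\vartheta'(d)\tau$ and $\Sigma[U]=-f\,(\vartheta'(d)\kappa+\vartheta''(d))\nabla d$, so that
\[
\gamma:=\partial_t\phi+\curl\Sigma[U]=\vartheta'(d)\,(\partial_td-f\,\partial_\tau\kappa).
\]
By \eqref{law}, $\gamma$ vanishes on $\Gamma_t$, and so $|\gamma|\lesssim|\vartheta(d)|$. Since $\phi=0$ and $\Sigma[U]\cdot\tau=0$ on $\Gamma_t$,
\[
\frac d{dt}\int_{\Omega_t}\phi=\int_{\Omega_t}\partial_t\phi=\int_{\Omega_t}\gamma .
\]
Subtracting \eqref{closure}, we get $\F'=\int(\one_{\Omega_t}-q)\gamma+O(\E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By Stokes' formula, $\int_{\Omega_0}\curl X(0)=L$. Hence
\[
\E(0)=P_\e(q(0))-L+\int(\one_{\Omega_0}-q(0))\curl X(0)+C_0\e^2\lesssim\delta,
\]
and clearly $\F(0)\lesssim\delta$. By Lemmas \ref{lem:energy} and \ref{lem:vol} and Gronwall's lemma, $\E+\F\lesssim\delta$ on $[0,T]$. For $0<\ell\le d_0/2$,
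\[
\|q(t)-\one_{\Omega_t}\|_{L^1}\le\big|\{|d|<\ell\}\big|+\F(t)/\ell\lesssim\ell+\delta/\ell .
\]
The choice $\ell=\min(\sqrt\delta,d_0/2)$ gives \eqref{main}.

If $q(0)=\one_{\Omega_0}$, then $m(x,y)=|q(x)-q(y)|$ at $t=0$, and
\[
\int|\one_{\Omega_0}(x+r\omega)-\one_{\Omega_0}(x)|\,dx\le r\int_{\Gamma_0}|\omega\cdot\nu|\,ds .
\]
Integrating in $\omega$ gives $\|\mu_r\|\le L$. So $P_\e(q(0))\le L$ and $\delta=\e^2$.
\end{proof}

\section{Self-similar solutions and vortex patches}\label{sec5}

\subsection{Approximation by closed curves}

If $\kappa/\sqrt2$ is a smooth solution of \eqref{mkdv}, the equations
\[
\partial_s\theta=\kappa,\quad\partial_t\theta=-\partial_s^2\kappa-\tfrac12\kappa^3,\qquad\partial_sz=e^{i\theta},\quad\partial_tz=-\big(i\partial_s\kappa+\tfrac12\kappa^2\big)e^{i\theta}
\]
are compatible. So $\kappa$ is the curvature of a solution of \eqref{GP}, which is unique up to a time-independent rigid motion. In particular, closed curves remain closed. To keep the curves embedded, we use the Fourier norm in which self-similar solutions are bounded.

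\begin{lem}\label{lem:chord}
If a curve $z:\R\to\mathbb C$, parametrised by arclength, has curvature $\kappa\in L^2$ with $\|\hat\kappa\|_{L^\infty}\le1$, then $|z(s)-z(s')|\ge|s-s'|/\sqrt2$ for all $s,s'$.
\end{lem}

\begin{proof}
The function $\theta(\cdot+l)-\theta$ is, up to sign, the convolution of $\kappa$ with the indicator of an interval of length $|l|$. By Plancherel's theorem, $\|\theta(\cdot+l)-\theta\|_{L^2}^2\le|l|$. For an interval $I$ of length $\ell$, we get
\[
\ell^2-\Big|\int_Ie^{i\theta}\Big|^2=\iint_{I^2}\big(1-\cos(\theta(s)-\theta(s'))\big)\,ds\,ds'\le\frac12\int_{-\ell}^{\ell}|l|\,dl=\frac{\ell^2}2 .\qedhere
\]
\end{proof}

We also need the following consequence of \cite[Theorems 1 and 2]{CCV21}.

\begin{thm*}
Let $u_1$ be real valued, and assume that
\[
\|u_1\|_*=\|\hat u_1\|_{L^\infty}+\|\partial_\xi(e^{-i\xi^3}\hat u_1)\|_{L^2(0,\infty)}
\]
is small enough. There is a unique solution $u$ of \eqref{mkdv} on $[1,\infty)$ with $u(1)=u_1$ such that $e^{-it\xi^3}\hat u(t)$ is continuous in time with values in $C_b(0,\infty)$, and its $\xi$-derivative is locally bounded in time in $L^2(0,\infty)$. It satisfies
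\begin{equation}\label{CCV}
\sup_{t\ge1}\|\hat u(t)\|_{L^\infty}\lesssim\|u_1\|_*,\qquad\|u(t)-S(t)\|_{L^\infty}=o(t^{-1/3})\quad\text{as }t\to\infty .
\end{equation}
Here $S$ is the self-similar solution, with smooth and bounded profile, such that $\hat S(1,0^+)=\hat u_1(0^+)$.
\end{thm*}

\begin{proof}[Proof of Theorem \ref{th2}]
\emph{Step 1: rounding the singularity.} Let $\chi\in C_c^\infty((-2,2))$ be equal to $1$ on $[-1,1]$. Let $z_0$ be the curve $\chi(s)s+(1-\chi(s))Z_0(s)$, reparametrised by arclength with $z_0(0)=0$, and let $\kappa_0$ be its curvature. For $\pm s\ge3$ we have $z_0(s)=Z_0(s-s_\pm)$ and $\kappa_0(s)=\alpha/(s-s_\pm)$, with $s_\pm=O(|c|+|\alpha|)$. The function $\kappa_0-\alpha s/(1+s^2)$ is thus $O((|c|+|\alpha|)\jap s^{-2})$, as are its derivatives, and its integral is $c$. It follows that
\[
\kappa_0\in H^\infty,\qquad\|\kappa_0\|_*\lesssim|c|+|\alpha|,\qquad\hat\kappa_0(0^+)=c-i\pi\alpha .
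\]

Let $u$ be the global $H^\infty$ solution of \eqref{mkdv} with $u(1)=\kappa_0/\sqrt2$. The equation for $u(t)-u(1)$ has a source term $O(\jap s^{-4})$, and the usual weighted energy estimate shows that $s\,(u(t)-u(1))$ is locally bounded in time in $L^2$. So $u$ belongs to the uniqueness class above, and \eqref{CCV} holds. Let $z$ be the solution of \eqref{GP} with $z(0)=z_0$ and curvature $\kappa(t)=\sqrt2u(1+t)$. By \eqref{CCV} and Lemma \ref{lem:chord}, for all $t\ge0$,
\begin{equation}\label{chord}
|z(t,s)-z(t,s')|\ge|s-s'|/\sqrt2,\qquad|\kappa(t,s)|\lesssim(1+t)^{-1/3}.
\end{equation}

\emph{Step 2: rescaling.} Let $z^\lambda(t,s)=\lambda^{-1-i\alpha}z(\lambda^3t,\lambda s)$, which solves \eqref{GP}, and let $\lambda\to\infty$. Since $Z_0(\lambda s)=\lambda^{1+i\alpha}Z_0(s)$ and $z_0-Z_0$ is bounded, $z^\lambda(0)\to Z_0$ uniformly. By \eqref{CCV}, the curvature $\kappa^\lambda$ tends to $\sqrt2S$ locally uniformly for $t>0$. Moreover
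\[
|\partial_sz^\lambda|=1,\qquad|\partial_tz^\lambda+\partial_s^3z^\lambda|=\tfrac32(\kappa^\lambda)^2\lesssim t^{-2/3}.
\]
Mollifying in $s$ at scale $|t-t'|^{1/3}$, we obtain $|z^\lambda(t,s)-z^\lambda(t',s)|\lesssim|t-t'|^{1/3}$.

So a subsequence converges locally uniformly on $[0,\infty)\times\R$, together with its $s$-derivative for $t>0$. The limit $Z$ solves \eqref{GP} for $t>0$, has curvature $\sqrt2S$, and satisfies $Z(0)=Z_0$. These properties determine $Z$, so the whole family converges. The first inequality of \eqref{chord} passes to the limit, and each $Z(t)$ is properly embedded.

\emph{Step 3: closing the curve.} The curve $Z_0$ crosses the unit circle transversally at two points. So there is a positively oriented Jordan curve $\mathcal C$, smooth except at the origin, which coincides with the oriented curve $Z_0$ in the unit disc. The curve $n^{1+i\alpha}\mathcal C$ coincides with $Z_0$ in the disc of radius $n$. We round it at the origin as in Step 1. This gives a smooth closed curve $z_{n,0}$ of length $L_n\sim n$, equal to $z_0$ for $|s|\le n/2$. Its curvature and the derivatives of its curvature are $O(\jap s^{-1})$ for $|s|\le L_n/2$. As chords and arcs are comparable on $\mathcal C$, there is $C_1$ independent of $n$ such that
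\begin{equation}\label{far}
|z_{n,0}(s)-z_{n,0}(s')|\ge|s-s'|/C_1-C_1\qquad\text{for }|s-s'|\le L_n/2 .
\end{equation}

Let $z_n$ be the closed solution of \eqref{GP} with data $z_{n,0}$, and $\kappa_n$ its curvature. The conservation laws of \eqref{mkdv} control the $H^2$ norm, with constants independent of the period $L_n\ge1$. So $\kappa_n$ is bounded in $L^\infty_tH^2$, and $\kappa_n$ and $\partial_tz_n$ are uniformly bounded.

Let $|s_n|\le L_n/2$. A subsequence of $\kappa_n(t,s_n+\cdot)/\sqrt2$ converges locally uniformly to a solution of \eqref{mkdv} in $L^\infty_tH^2(\R)$. Such a solution is determined by its initial value. Hence the limit of $\kappa_n(t,s_n+\cdot)$ is a translate of $\kappa$ if $s_n$ converges, and is $0$ if $|s_n|\to\infty$. In particular $z_n\to z$ and $\partial_sz_n\to\partial_sz$ locally uniformly.

Given $T$, we claim that $z_n$ is embedded on $[0,T]$ for large $n$. Otherwise, along a subsequence, $z_n(t_n,s_n)=z_n(t_n,s_n+l_n)$ with $t_n\le T$ and $0<l_n\le L_n/2$. The numbers $l_n$ are bounded above, by \eqref{far} and the bound on $\partial_tz_n$. They are bounded away from $0$, by the bound on $\kappa_n$. In the limit we obtain a double point on some $z(t)$ or on a straight line, which contradicts \eqref{chord}.

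\emph{Step 4: conclusion.} By \eqref{far}, $|z_n(t,s)|\ge|s|/C_1-C(1+t)$ for $|s|\le L_n/2$. So if $n_j$ grows fast enough, the curves $j^{-1-i\alpha}z_{n_j}(j^3t,js)$ have the following properties. They are embedded for $t\le j$. They converge to $Z$ in the sense of Step 2. Their parts with $|s|$ large stay outside any given disc, locally uniformly in $t$ and for all large $j$.

Let $\Omega_{j,t}$ be the domains which they enclose. On a compact connected subset of $[0,\infty)\times\R^2$ which avoids the curves $Z(t)$, the function $\one_{\Omega_{j,t}}(x)$ is constant for large $j$. Each $Z(t)$, including $Z(0)$, has arcs on which the convergence is $C^1$, and there $\Omega_{j,t}$ lies on the left. So this constant is the value of $\one_{\Omega_t^*}$. By \eqref{chord}, thin neighbourhoods of $Z(t)$ have small area in any disc, locally uniformly in $t$. Therefore $\one_{\Omega_{j,t}}\to\one_{\Omega_t^*}$ in $L^1_{\rm loc}$, locally uniformly in $t\ge0$.

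We set $D_j=\Omega_{j,0}$. By Theorem \ref{th1} we can choose $\e_j\le1/j$ so small that $\|q_j(t)-\one_{\Omega_{j,t}}\|_{L^1}\le1/j$ for $t\le j$.
\end{proof}

\subsection{The sharp corner}

To prove Theorem \ref{th3} at a time $t_*\ge1$, we set $\e=t_*^{-1/3}$ and replace $q$ by $q(t/\e^3,x/\e)$. We are then given a front of \eqref{V} on $[0,1]$ with
\begin{equation}\label{data}
\|q(0)-\one_{W_p}\|_{L^1}=\e^2M_0,
\end{equation}
where $M_0$ is the $L^1$ norm of the original perturbation. We must show that
\begin{equation}\label{goal}
\Big|\int(h(1)-p\mathcal A)\,\varphi\Big|\lesssim p^2+\e(1+M_0).
\end{equation}
All constants below are independent of $p$, for $|p|\le p_0\le\frac12$.

We calibrate with the vertical translates of a fixed rounded wedge. Fix a smooth, even, convex function $\varrho$ with $\varrho(x_1)=|x_1|$ for $|x_1|\ge1$. Let $\bar h=p\varrho$ and $\bar q=\one_{\{x_2>\bar h(x_1)\}}$, and denote by $\bar\psi,\bar v,\bar m$ the quantities associated with $\bar q$. Set
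\[
\tilde q=q-\bar q\in L^1(\R^2),\qquad\eta=h-\bar h=-\int\tilde q\,dx_2 .
\]
For a function of one variable we write $[\eta]=\eta(x_1)-\eta(y_1)$. In this subsection,
\begin{gather*}
\sigma(x,y)=\sgn\big(x_2-y_2-[\bar h]\big),\qquad n(x,y)=m(x,y)-\sigma(x,y)(q(x)-q(y))\ge0,\\
\D(t)=\frac14\iint G(x-y)\,n(x,y)\,dx\,dy .
\end{gather*}
As $n=0$ almost everywhere when $q=\bar q$,
\begin{equation}\label{msplit}
m=\bar m+\sigma(x,y)\,(\tilde q(x)-\tilde q(y))+n .
\end{equation}
In particular $n\le2|\tilde q(x)|+2|\tilde q(y)|$, and $\D$ is finite. The curvature is replaced by the function
\begin{equation}\label{K}
\K(x_1)=\frac12\int G(x-y)\,\sigma(x,y)\,dy=-\int_\R\int_0^{[\bar h]}G(x_1-y_1,\ell)\,d\ell\,dy_1 ,
\end{equation}
which is also equal to $\frac12\|G\|_{L^1}-\bar\psi(x_1,\bar h(x_1))$.

\begin{lem}\label{lem:K}
We have $\|\K\|_{W^{2,1}\cap W^{2,\infty}}\lesssim|p|$, and $\D-\int\K\eta$ is constant in time.
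\end{lem}

\begin{proof}
Let $\theta(x_1,r)$ be the angle of the chord of signed length $r$ of the graph of $\bar h$ issued from $(x_1,\bar h(x_1))$. It is defined by
\[
\tan\theta=\int_0^1\bar h'(x_1+\ell r\cos\theta)\,d\ell .
\]
In polar coordinates, $\K(x_1)=\int_0^\infty G(r,0)\,\big(\theta(x_1,r)-\theta(x_1,-r)\big)\,r\,dr$. The difference of the two angles vanishes for $|x_1|\ge1+r$. It is enough to show that its norm in $W^{2,1}\cap W^{2,\infty}$ is $O(|p|r)$.

For $r\le1$, this holds because $\theta$ is smooth in $(x_1,r,p)$, by the implicit function theorem, and vanishes for $p=0$. For $|r|\ge1$, we have $|\theta|\le|p|$ and
\[
\partial_{x_1}\theta=\frac{\bar h'(x_1+r\cos\theta)-\bar h'(x_1)}{r\,\big(\cos\theta+\bar h'(x_1+r\cos\theta)\sin\theta\big)} .
\]
So $\partial_{x_1}\theta$, and then $\partial_{x_1}^2\theta$, are $O(|p|/|r|)$. This proves the first claim.

By \eqref{msplit},
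\[
\D-\int\K\eta=\frac14\iint G(x-y)\,(m-\bar m)=\int\tilde q\,\Big(\frac12\|G\|_{L^1}-\bar\psi-\frac12G*\tilde q\Big).
\]
We mollify $\tilde q$ and $\bar\psi$ in the last expression, as in Lemma \ref{lem:cons}. The field $qv-\bar q\bar v$ is integrable, and $\dv(\bar q\bar v)$ is a finite measure because $\K'\in L^1$. So $\partial_tq^k$ is bounded in $L^1$. If $\chi_R$ is a radial cut-off at scale $R$, the time derivative of the mollified expression is
\[
\int\partial_tq^k\,\Big(\frac12\|G\|_{L^1}-\psi^k\Big)=\lim_{R\to\infty}\int(qv)^k\cdot\nabla\Big(\chi_R\Big(\frac12\|G\|_{L^1}-\psi^k\Big)\Big).
\]
For $q=\bar q$, the last integrand is odd in $x_1$ and its integral is zero. We subtract it. Each remaining term has an integrable factor, so the limit is
\[
-\int\big((qv)^k\cdot\nabla\psi^k-(\bar q\bar v)^k\cdot\nabla\bar\psi^k\big).
\]
For the same reason, this is bounded and tends to $-\int(qv\cdot\nabla\psi-\bar q\bar v\cdot\nabla\bar\psi)=0$ as $k\to\infty$.
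\end{proof}

Let $w(r)=\e^{-3}\big(g(|r|/\e)+(1+|r|/\e)^{-8}\big)$, so that $\int w(r)r^2dr\lesssim1$.

\begin{lem}\label{lem:wedge}
Let $\phi\in W^{2,1}\cap W^{2,\infty}(\R)$. Then for $0<\beta\le1$,
\begin{equation}\label{coerc}
\iint w(x_1-y_1)\,|[\eta]|\,|[\phi']|\,dx_1dy_1\lesssim\beta\|\phi''\|_{L^1}+\beta^{-1}\|\phi''\|_{L^\infty}\D ,
\end{equation}
and for almost every $t$,
\begin{equation}\label{eta}
\frac d{dt}\int\eta\phi=\int\K\phi'-\frac12\iint G(x_1-y_1,[\bar h])\,[\eta]\,[\phi']\,dx_1dy_1+O\big(\|\phi''\|_{L^\infty}\D\big).
\end{equation}
The constants do not depend on $\phi$. Finally, $\D(0)\lesssim p^2+\e M_0$.
\end{lem}

\begin{proof}
The shear $\Theta(x)=(x_1,x_2+\bar h(x_1))$ preserves areas and changes distances by a factor at most $2$. For $\zeta\in\R^2$ let
\[
\mathcal N(\zeta)=\int n(\Theta(y+\zeta),\Theta(y))\,dy .
\]
In this integral $\sigma=\sgn\zeta_2$, so \eqref{triangle} gives $\mathcal N(j\zeta)\le j\mathcal N(\zeta)$ for integers $j\ge1$. We apply \eqref{scales} with $A=0$, $F(\rho)=(\e\rho)^{-1}\int_{\Sp}\mathcal N(\e\rho\omega/2)\,d\omega$, and the second weight in \eqref{weights}. As $g$ is nonincreasing, this yields
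\begin{equation}\label{wN}
\int w(|\zeta|/2)\,\mathcal N(\zeta)\,d\zeta\lesssim\int G(2\zeta)\,\mathcal N(\zeta)\,d\zeta\lesssim\D .
\end{equation}

\emph{Proof of \eqref{coerc}.} Let $x_1=y_1+\zeta_1$. We have $\int\big(q(\Theta(y+\zeta))-q(\Theta(y))\big)dy_2=\zeta_2-[\eta]$. Since $n(x,y)\ge-2\sigma(x,y)(q(x)-q(y))$,
\begin{equation}\label{slice}
\int n(\Theta(y+\zeta),\Theta(y))\,dy_2\ge2\big([\eta]\sgn\zeta_2-|\zeta_2|\big)_+ .
\end{equation}
We average over the $\zeta_2$ which have the sign of $[\eta]$ and satisfy $|\zeta_2|\le\beta|\zeta_1|$. This gives
\[
|[\eta]|\le\beta|\zeta_1|+\frac1{2\beta|\zeta_1|}\int_{|\zeta_2|\le|\zeta_1|}\int n(\Theta(y+\zeta),\Theta(y))\,dy_2\,d\zeta_2 .
\]
Multiply by $w(\zeta_1)|[\phi']|$ and integrate in $(y_1,\zeta_1)$. For the first term, use $\int|[\phi']|\,dy_1\le|\zeta_1|\|\phi''\|_{L^1}$. For the second, use $|[\phi']|\le|\zeta_1|\|\phi''\|_{L^\infty}$, $w(\zeta_1)\le w(|\zeta|/2)$ and \eqref{wN}.

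\emph{Proof of \eqref{eta}.} The integral of $|v|$ over vertical strips of unit width is bounded. So we may test the equation with $\phi(x_1)$, and $\frac d{dt}\int\eta\phi=-\int qv_1\phi'$. The proof of \eqref{transport} applies with $U=(0,-\phi')$: the integrals converge absolutely, and $\int U\cdot\nabla\psi=-\|G\|_{L^1}\int\phi'=0$. Thus
\[
\frac d{dt}\int\eta\phi=-\frac14\iint\partial_2G(x-y)\,[\phi']\,m(x,y)\,dx\,dy .
\]
We insert \eqref{msplit}. The term with $\bar m$ is
\[
-\int\bar q\,\bar v_1\phi'=\int\phi'\int_{\bar h}^\infty\partial_2\bar\psi\,dx_2\,dx_1=\int\K\phi' .
\]
For the term linear in $\tilde q$, we use $\int\partial_2G(x-y)\,\sigma(x,y)\,dy_2=-2G(x_1-y_1,[\bar h])$. It gives the second term in \eqref{eta}. Finally, $|\partial_2G(x-y)[\phi']|\lesssim\|\phi''\|_{L^\infty}w(|x-y|)$ by \eqref{hyp}, so the term with $n$ is controlled by \eqref{wN}.

\emph{Estimate of $\D(0)$.} If $q$ is the indicator of the region above a graph, \eqref{slice} is an equality, and its integral in $\zeta_2$ is $[\eta]^2$. Hence for $q=\one_{W_p}$,
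\[
\D\le\frac14\iint G(x_1-y_1,0)\,[\eta]^2\,dx_1dy_1\le\frac12\|\eta'\|_{L^2}^2\lesssim p^2 .
\]
By \eqref{data}, the perturbation changes $\D(0)$ by $O(\|G\|_{L^1}\e^2M_0)=O(\e M_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
We first bound $\D$. If $p=0$, it is constant. Otherwise we take $\phi=\K$ in \eqref{eta}, and $\beta=|p|$ in \eqref{coerc}. As $\int\K\K'=0$, Lemma \ref{lem:K} gives $|\D'|\lesssim p^2+\D$. In both cases,
\begin{equation}\label{Dbound}
\sup_{0\le t\le1}\D(t)\lesssim p^2+\e M_0 .
\end{equation}

Next we flatten the kernels. For $|\ell|\le|p||r|$, \eqref{hyp} gives $|G(r,\ell)-G(r,0)|\lesssim p^2w(r)$. We use this in \eqref{eta}, with \eqref{coerc} for $\beta=1$. We also use it in the identity
\[
\int\K\phi'=-\frac12\iint[\phi']\int_0^{[\bar h]}G(x_1-y_1,\ell)\,d\ell\,dx_1dy_1,
\]
which follows from \eqref{K}. Since $h=\bar h+\eta$, we obtain from \eqref{Dbound}
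\begin{equation}\label{flat}
\frac d{dt}\int\eta\phi=-\frac12\iint G(x_1-y_1,0)\,[h]\,[\phi']\,dx_1dy_1+O\big((p^2+\e M_0)\|\phi''\|_{L^1\cap L^\infty}\big).
\end{equation}

We conclude by duality. Let $\Lambda_\e(\xi)=\int_\R G(r,0)(1-\cos r\xi)\,dr$ and $\Lambda_0(\xi)=\xi^2$. We have $\int G(r,0)r^2dr=2$ and $\int G(r,0)r^4dr\lesssim\e^2$. So $\Lambda_\e-\Lambda_0$ and its first two derivatives are $O(\e^2\jap\xi^4)$. Define $\phi_\e$, and likewise $\phi_0$, by
\[
\hat\phi_\e(t,\xi)=e^{i(t-1)\xi\Lambda_\e(\xi)}\hat\varphi(\xi).
\]
Then $\phi_0$ is the Schwartz solution of $\partial_t\phi_0+\phi_0'''=0$ with $\phi_0(1)=\varphi$. Moreover, $\jap{x_1}^2(\phi_\e-\phi_0)=O(\e^2)$ in every $H^k$, uniformly on $[0,1]$. By construction,
\[
\int h\,\partial_t\phi_\e=\frac12\iint G(x_1-y_1,0)\,[h]\,[\phi_\e']\,dx_1dy_1 .
\]
With \eqref{flat}, this gives $\frac d{dt}\int h\phi_\e=O(p^2+\e M_0)$. Integrating on $[0,1]$ and using \eqref{data},
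\[
\int h(1)\varphi=p\int|x_1|\,\phi_0(0,x_1)\,dx_1+O\big(p^2+\e(1+M_0)\big).
\]
The Airy flow preserves the duality between $\mathcal S'$ and $\mathcal S$, so the integral on the right is $\int\mathcal A\varphi$. This proves \eqref{goal}.
\end{proof}

\begin{nb}\label{nb:exist}
Let us explain why, for the kernels \eqref{ex} and $\e=1$, compactly supported perturbations of $\one_{W_p}$ generate global fronts. Let $F(t)=\int e^{\gamma(t)|x|}|q-\one_{W_p}|$ with $0<\gamma\le\frac14$. The only source in the transport equation for $|q-\one_{W_p}|$ is the flux $|v\cdot\nu|$ through $\partial W_p$. Half-planes are stationary and the kernel decays exponentially. So the weighted integral of this flux is at most
\[
C+C\int e^{\gamma|x|}\,|q-\one_{W_p}|\,\Big(1+\ln_+\frac1{\dist(x,\partial W_p)}\Big)dx .
\]
We separate the region where $\dist(x,\partial W_p)\le e^{-2\gamma|x|}$, and choose $\gamma'=-C_2\gamma$ with $C_2$ large. This gives $F'\lesssim F+1/\gamma$, uniformly along the approximation by mollified kernels.
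\end{nb}

\begin{thebibliography}{99}

\bibitem{Bu20} B. H. Burgess, Thin-jet scaling in large-scale shallow water quasigeostrophic flow, \emph{Geophys. Astrophys. Fluid Dyn.} 114 (2020).

\bibitem{Ca20} X. Cabr\'e, Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory, \emph{Ann. Mat. Pura Appl.} 199 (2020).

\bibitem{CC22} S. Correia and R. C\^ote, Perturbation at blow-up time of self-similar solutions for the modified Korteweg-de Vries equation, arXiv:2201.03240.

\bibitem{CC24} S. Correia and R. C\^ote, Sharp blow-up stability for self-similar solutions of the modified Korteweg-de Vries equation, arXiv:2402.16423.

\bibitem{CCV20} S. Correia, R. C\^ote and L. Vega, Asymptotics in Fourier space of self-similar solutions to the modified Korteweg-de Vries equation, \emph{J. Math. Pures Appl.} 137 (2020); arXiv:1807.02302.

\bibitem{CCV21} S. Correia, R. C\^ote and L. Vega, Self-similar dynamics for the modified Korteweg-de Vries equation, \emph{Int. Math. Res. Not.} (2021); arXiv:1904.04524.

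\bibitem{dPJMW26} M. del Pino, R. Juneman, M. Musso and J. Wei, On the vortex filament conjecture for the Gross-Pitaevskii equation, arXiv:2609.13078.

\bibitem{DHR19} D. G. Dritschel, T. Hmidi and C. Renault, Imperfect bifurcation for the quasi-geostrophic shallow-water equations, \emph{Arch. Ration. Mech. Anal.} 231 (2019).

\bibitem{DK21} K. Dunst and P. Kokocki, Double spiral singularities for a flow of regular planar curves, \emph{SIAM J. Math. Anal.} 53 (2021).

\bibitem{EO15} S. Esedo\=glu and F. Otto, Threshold dynamics for networks with arbitrary surface tensions, \emph{Comm. Pure Appl. Math.} 68 (2015).

\bibitem{FH20} J. Fischer and S. Hensel, Weak-strong uniqueness for the Navier-Stokes equation for two fluids with surface tension, \emph{Arch. Ration. Mech. Anal.} 236 (2020).

\bibitem{GP92} R. E. Goldstein and D. M. Petrich, Solitons, Euler's equation, and vortex patch dynamics, \emph{Phys. Rev. Lett.} 69 (1992), 555--558.

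\bibitem{HR21} T. Hmidi and E. Roulley, Time quasi-periodic vortex patches for quasi-geostrophic shallow-water equations, arXiv:2110.13751.

\bibitem{JSe17} R. L. Jerrard and C. Seis, On the vortex filament conjecture for Euler flows, \emph{Arch. Ration. Mech. Anal.} 224 (2017).

\bibitem{JSm15} R. L. Jerrard and D. Smets, On the motion of a curve by its binormal curvature, \emph{J. Eur. Math. Soc.} 17 (2015), 1487--1515.

\bibitem{MMO26} M. Maga\~na, J. Mateu and J. Orobitg, The regularity of the boundary of vortex patches for the quasi-geostrophic shallow-water equations, arXiv:2602.22767.

\bibitem{MR23} M. M\"uller and F. Rupp, A Li-Yau inequality for the 1-dimensional Willmore energy, \emph{Adv. Calc. Var.} 16 (2023).

\bibitem{NDS93} J. Nycander, D. G. Dritschel and G. G. Sutyrin, The dynamics of long frontal waves in the shallow-water equations, \emph{Phys. Fluids A} 5 (1993), 1089--1091.

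\bibitem{Pa20} V. Pagliari, Halfspaces minimise nonlocal perimeter: a proof via calibrations, \emph{Ann. Mat. Pura Appl.} 199 (2020).

\bibitem{PV07} G. Perelman and L. Vega, Self-similar planar curves related to modified Korteweg-de Vries equation, \emph{J. Differential Equations} 235 (2007), 56--73.

\bibitem{YZ24} F. Yan and Q. Zhang, Global solutions of quasi-geostrophic shallow-water fronts, \emph{J. Differential Equations} (2024).

\end{thebibliography}

\end{document}
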